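\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,latexsym}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Int}{\mathrm{Int}}
\newcommand{\cInt}{\overline{\mathrm{Int}}}
\newcommand{\Ad}{\mathrm{Ad}\,}
\newcommand{\id}{\mathrm{id}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cZ}{\mathcal{Z}}
\title{Classification of actions of amenable groups on von Neumann algebras without central freeness}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We classify arbitrary actions of a countable discrete amenable group on an arbitrary von Neumann algebra with separable predual, up to strong cocycle conjugacy. For factors, the only obstruction beyond the pointwise ones is a relative characteristic invariant, and all its values occur on McDuff factors. The same argument classifies regular actions, in particular centrally free actions, of all second countable amenable locally compact groups on factors.
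\end{abstract}

\section{Introduction}

Actions of discrete amenable groups on injective factors were classified by Connes \cite{Co-auto}, \cite{Co-peri}, Jones \cite{J-act} and Ocneanu \cite{Ocn-act} in type II, and in \cite{ST}, \cite{KwST}, \cite{KtST} in type III. Masuda \cite{M-EK} adapted the intertwining argument of Evans and Kishimoto \cite{EvKi} to this theory. He proved that two centrally free actions of a discrete amenable group on a McDuff factor are strongly cocycle conjugate if they agree modulo approximately inner automorphisms.

This theorem has been extended in two directions. In the first one, freeness is kept and the acting object is generalized. Masuda and Tomatsu \cite{MT} treated Rohlin flows, Shimada \cite{Shi} Rohlin actions of locally compact abelian groups, and Tomatsu \cite{To} centrally free actions of amenable tensor categories. Recently Nishihara \cite{Ni} treated centrally free actions of amenable groups with a compact open subgroup. These results do not need the McDuff property. In the second direction, freeness is dropped and the algebra is assumed to be injective. Masuda \cite{M-unif} classified all actions of discrete amenable groups on injective factors by an intertwining argument. There he used the fact that a centrally trivial automorphism of an injective factor becomes inner on the core, which is false for general factors. (See \cite{HM} for the recent classification of flows with full Connes spectrum on the injective factor of type II$_1$.)

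In this paper we remove all the assumptions on the algebra and on the actions from the theorem of \cite{M-EK}, except for separability of the predual. Consider two actions of a countable amenable group which agree modulo approximately inner automorphisms. We prove in Theorem \ref{thm:main} that they are strongly cocycle conjugate if and only if their centrally trivial parts differ by a cocycle satisfying one explicit equivariance identity. For a factor, the obstruction to finding this cocycle is an element of Jones' group $\Lambda(G,N)$, where $N$ is the centrally trivial part of $G$. It is defined even when $N$ acts by outer automorphisms, and we show that it takes every value on a McDuff factor.

Our proof also applies to locally compact groups acting on factors, if central triviality is detected by equicontinuous centralizing sequences. We call such actions regular. Thus we remove the compact open subgroup from the classification of centrally free actions in \cite{Ni}, and we allow a centrally trivial part as well. An example at the end shows that the theorem is false without regularity. We do not treat nondiscrete groups acting on algebras with nontrivial center.

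The proof has three steps. First we use the central limit theorem to embed a Gaussian action in the central sequence algebra. Its stabilizers are exactly the centrally trivial parts, and this gives a Rohlin type theorem. Next we prove an approximation result and an approximate cohomology vanishing, both relative to the centrally trivial part. Finally we apply an abstract form of the intertwining argument.

Several ingredients have earlier sources. The pairing in Lemma \ref{lem:c} comes from Connes' proof that centrally trivial and approximately inner automorphisms commute modulo inner ones \cite{Co-auto}. It underlies Jones' invariant $\kappa$, and Kawahigashi's invariant $\nu$ for subfactors \cite{Kw}. The idea of carrying 2-cocycles through the intertwining argument, with the centrally trivial part fixed, is due to Masuda \cite{M-unif}. Our formulas for cochains are of Shapiro type, as in \cite{Ocn-act} and \cite{JT}. The central limit computation is classical \cite{GvW}, and Gaussian variables are used for central sequences of $C^*$-algebras in \cite{Ga}.

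\section{Preliminaries and notations}

Throughout, $M$ is a von Neumann algebra with separable predual, $Z(M)$ is its center, and $\varphi$ is a faithful normal state. We set $\|x\|_\varphi=\varphi(x^*x)^{1/2}$. The unit ball $M_1$ and the unitary group $U(M)$ carry the strong* topology. Let $\cH$ be the standard $M$-bimodule. We use the same letter for an automorphism and for its canonical implementation on $\cH$. The $u$-topology on the Polish group $\Aut(M)$ is the topology of pointwise convergence on $\cH$. Hence $\Ad u_k\circ\gamma\to\gamma'$ if and only if $\|u_k\gamma(\xi)-\gamma'(\xi)u_k\|\to0$ for all $\xi\in\cH$.

By $G$ we denote a second countable locally compact group. Actions and cocycles are continuous. Two actions $\alpha,\beta$ are \emph{strongly cocycle conjugate} if $\Ad v_g\circ\alpha_g=\theta\beta_g\theta^{-1}$ for some $\alpha$-cocycle $v$ and some $\theta\in\cInt(M)$.

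A bounded sequence $(x_k)$ in $M$ is \emph{centralizing} if $\|[x_k,\psi]\|\to0$ for all $\psi\in M_*$. Such sequences form a $C^*$-algebra, and they satisfy $\|x_k\xi-\xi x_k\|\to0$ for $\xi\in\cH$. For a free ultrafilter $\omega$, let $M^\omega$ and $M_\omega\subset M'\cap M^\omega$ be the algebras of \cite[Chapter 5]{Ocn-act}. We keep the names of automorphisms and of $\varphi$ for their extensions to $M^\omega$. The $\sigma$-weak limit along $\omega$ defines a faithful normal tracial conditional expectation $\tau:M_\omega\to Z(M)$.

For $\sigma\in\Aut(M)$, let $z(\sigma)$ be the largest projection $z\in Z(M)$ such that $z(\sigma(x_k)-x_k)\to0$ strongly for all centralizing sequences $(x_k)$. We call $\sigma$ \emph{centrally trivial} if $z(\sigma)=1$. Constant sequences show that $z(\sigma)\sigma(a)=z(\sigma)a$ for $a\in Z(M)$, and hence that $\sigma$ fixes $z(\sigma)$. We also have $z(\Ad u\circ\sigma)=z(\sigma)$ and $z(\gamma\sigma\gamma^{-1})=\gamma(z(\sigma))$. For an action $\alpha$ we write $z_g=z(\alpha_g)$. Then
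\[
z_gz_h\leq z_{gh},\qquad \alpha_g(z_h)=z_{ghg^{-1}},\qquad z_g\alpha_g(z_h)=z_gz_h .
\]

\begin{lem}\label{lem:c}
Let $\sigma\in\Aut(M)$ and $z=z(\sigma)$. There is a unique continuous map $c(\,\cdot\,,\sigma):\cInt(M)\to U(Mz)$ with $c(\Ad w,\sigma)=zw\sigma(w^*)$. It has the following properties.\\
$(1)$ $c(\theta\theta',\sigma)=\theta(c(\theta',\sigma))c(\theta,\sigma)$.\\
$(2)$ $\theta\sigma(x)\,c(\theta,\sigma)=c(\theta,\sigma)\,\sigma\theta(x)$ for $x\in M$.\\
$(3)$ $c(\gamma\theta\gamma^{-1},\gamma\sigma\gamma^{-1})=\gamma(c(\theta,\sigma))$ for $\gamma\in\Aut(M)$.\\
$(4)$ If $z(\sigma')=z$ and $\sigma'=\Ad b\circ\sigma$ on $Mz$ with $b\in U(Mz)$, then $c(\theta,\sigma')=\theta(b)c(\theta,\sigma)b^*$.
\end{lem}
\textbf{Proof.} The map $\Ad w\mapsto(z\sigma(w)w^*,\Ad w)$ is a well defined homomorphism from $\Int(M)$ to the Polish group $U(Mz)\rtimes\cInt(M)$. If $\Ad w_k\to\id$, then $(w_k)$ is centralizing, and so $z\sigma(w_k)w_k^*\to z$. Thus the homomorphism is continuous. Since the target is Polish, it extends continuously to $\cInt(M)$. The identities are immediate for inner $\theta,\theta'$, and follow in general by continuity. \hfill$\Box$

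\medskip
Let $\alpha$ be an action of $G$. A bounded sequence $(x_k)$ is \emph{equicontinuous} if $\alpha_{g_k}(x_k)-x_k\to0$ strongly* whenever $g_k\to e$. Let $\cC$ be the set of equicontinuous centralizing sequences. Let $\cB$ be the $C^*$-algebra generated by $\cC$ and the constant sequences. Both are $G$-invariant. We often use the same letter for an element of $\cB$ and its class in $M^\omega$.

\begin{lem}\label{lem:equi}
The set $\cC$ is a $C^*$-algebra. For $x,x',x''\in\cB$ and $\xi\in\cH$, the maps
\[
G\times M_1\ni(g,v)\mapsto x_kv\alpha_g(x'_k)x''_k\xi\in\cH,\qquad k\in\mathbf{N},
\]
form an equicontinuous family.
\end{lem}
\textbf{Proof.} Let $(y_k)$ be bounded and strongly null. Then $(y_kx_k)$ is strongly null if $(x_k)$ is constant. The same holds if $(x_k)$ is centralizing, since $y_kx_k\xi-y_k\xi x_k\to0$. Hence it holds for all $x\in\cB$. The identity
\[
\alpha_{g_k}(x_kx_k')-x_kx_k'=\alpha_{g_k}(x_k)(\alpha_{g_k}(x_k')-x_k')+(\alpha_{g_k}(x_k)-x_k)x_k'
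\]
now shows that $\cC$ is a $C^*$-algebra and that all elements of $\cB$ are equicontinuous. If $(g_k,v_k)\to(g,v)$, then both $x_kv_k(\alpha_{g_k}(x_k')-\alpha_g(x_k'))x_k''$ and $x_k(v_k-v)\alpha_g(x_k')x_k''$ are strongly null. Since each of our maps is continuous, this proves the lemma. \hfill$\Box$

\medskip
We will combine this lemma with the following consequence of the Arzel\`a--Ascoli theorem and the tightness of finite Borel measures.
\begin{quote}
$(*)$ For a uniformly bounded equicontinuous sequence of functions on a Polish space, the limit along $\omega$ is uniform on compact sets, and commutes with integration against any finite Borel measure.
\end{quote}

The image of $\cB$ lies in the equicontinuous part $M^\omega_\alpha$ of $M^\omega$. This is a von Neumann algebra on which $G$ acts continuously (\cite[Section 3]{MT}, \cite[Section 1.1]{SW}).

When $M$ is a factor, put $N(\alpha)=\{g\mid z_g=1\}$. We say that $\alpha$ is \emph{regular} if every $g\notin N(\alpha)$ acts nontrivially on the image of $\cC$ in $M_\omega$. By passing to subsequences, we see that this holds exactly when $N(\alpha)$ is the kernel of the action on $M_{\omega,\alpha}=M_\omega\cap M^\omega_\alpha$. In this case $N(\alpha)$ is a closed normal subgroup. All actions of discrete groups are regular. As in \cite{Ni}, we call $\alpha$ \emph{centrally free} if it is faithful on $M_{\omega,\alpha}$, that is, if it is regular and $N(\alpha)=\{e\}$.

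From now on we treat the following two cases together.
\begin{itemize}
\item[(D)] $G$ is a countable discrete amenable group, and $M$ and $\alpha$ are arbitrary.
\item[(F)] $M$ is a factor, $\alpha$ is regular, and $G/N$ is amenable, where $N=N(\alpha)$.
\end{itemize}

\section{Rohlin type theorem}

We first construct an abelian subalgebra of $M_\omega$ on which $G$ acts as freely as possible.

\begin{lem}\label{lem:gauss}
There is a $G$-invariant abelian von Neumann algebra $A\subset M_\omega$, generated by $Z(M)$ and countably many elements of $\cC$, with the following property. It has a realization $(A,\varphi)=L^\infty(Y,\mu)$, $\alpha_g(a)(y)=a(g^{-1}y)$, on a standard Borel $G$-space $Y$, such that:\\
in case {\rm(D)}, $z_g$ is the characteristic function of $\{y\mid gy=y\}$ for each $g$;\\
in case {\rm(F)}, $(Y,\mu)=(Y_0,\mu_0)^{\mathbf N}$ with the diagonal action, where $(Y_0,\mu_0)$ carries a free probability measure preserving action of $G/N$.
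\end{lem}
\textbf{Proof.} Choose a countable set $S$ of self-adjoint elements of $\cC$ such that
\begin{equation}\label{eq:S}
\bigvee_{x\in S}\mathrm{supp}\,\tau\bigl((\alpha_g(x)-x)^2\bigr)=1-z_g,\qquad g\in G.
\end{equation}
In case (D) this is possible since $Z(M)$ is $\sigma$-finite and $\cC$ is closed under taking subsequences. In case (F) the open sets $\{g\mid\alpha_g(x)\ne x\mbox{ in }M_\omega\}$ cover $G\setminus N$, and we take a countable subcover. Let $\Gamma\subset G$ be a countable dense subgroup. Let $V\subset\cC$ be the additive group generated by $\alpha_g(x-\tau(x))$, $g\in\Gamma$, $x\in S$.

Fix $J\in\mathbf N$ and indices $k(i,j)\in\mathbf N$, $1\leq i,j\leq J$. For self-adjoint $x\in\cC$ and $i\leq J$, set
\[
w(i,x)=\prod_{j=1}^J\exp\bigl(\sqrt{-1}J^{-1/2}x_{k(i,j)}\bigr)\in U(M).
\]
Then $\alpha_g(w(i,x))=w(i,\alpha_g(x))$. Consider a word $w(i_1,x^1)^{\varepsilon_1}\cdots w(i_p,x^p)^{\varepsilon_p}$ with $\varepsilon_t=\pm1$ and $\tau(x^t)=0$. Let the indices $k(i,j)$ tend to $\omega$ one after another, in a fixed order. At each step, the factors containing the moving index commute asymptotically with all other factors. In the $\sigma$-weak limit they are therefore replaced by $\tau$ of their product. So the iterated limit of the word is
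\[
\prod_i\tau\Bigl(\prod_{t:\,i_t=i}\exp(\sqrt{-1}J^{-1/2}\varepsilon_tx^t)\Bigr)^J .
\]
Put $h_i=\sum_{t:\,i_t=i}\varepsilon_tx^t$. Since $\tau$ is tracial, the $i$-th factor is
\[
\bigl(1-\tau(h_i^2)/(2J)+O(J^{-3/2})\bigr)^J,
\]
where the constant depends only on $\sum_t\|x^t\|$. Hence, as $J\to\infty$, the iterated limit converges in norm to
\begin{equation}\label{eq:gauss}
\exp\Bigl(-\frac12\sum_i\tau(h_i^2)\Bigr)\in Z(M).
\end{equation}

The iterated limit of $\|[w(i,x),\psi]\|$ is $0$ for $\psi\in M_*$. In case (F), each of the successive limits of $\varphi(w(i,x)^*\alpha_g(w(i,x)))$ is uniform for $g$ in compact sets. Indeed, up to a bounded scalar factor independent of the moving index $k$, the function has the form $\varphi(x_k'^*\alpha_g(x_k'))$ with $x'\in\cB$, so Lemma \ref{lem:equi} and $(*)$ apply.

We now choose the indices for each $J$ so as to meet finitely many approximation requirements, which increase with $J$. We obtain unitaries $w_J(i,x)$, $x\in V$, with the following properties. (Put $w_J(i,x)=1$ for $i>J$.)
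\begin{itemize}
\item[(i)] $W(i,x)=(w_J(i,x))_J$ is centralizing, and $\alpha_g(W(i,x))=W(i,\alpha_g(x))$ for $g\in\Gamma$.
\item[(ii)] The value of $\tau$ on each word in the $W(i,x)$ is given by (\ref{eq:gauss}).
\item[(iii)] In case (F), $\varphi(w_J(i,x)^*\alpha_g(w_J(i,x)))\to\exp(-\tau((\alpha_g(x)-x)^2)/2)$ uniformly on compact subsets of $G$.
\end{itemize}
If $g_J\to e$, then $\alpha_{g_J}(w_J(i,x))-w_J(i,x)\to0$ strongly. This is trivial in case (D) and follows from (iii) in case (F). The adjoints also tend to $0$, by the identity $\gamma(w^*)-w^*=\gamma(w^*)(w-\gamma(w))w^*$ and (i). Thus $W(i,x)\in\cC$.

A unitary of $M_\omega$ on which $\tau$ takes the value $1$ is equal to $1$. So (ii) shows that the $W(i,x)$ commute in $M_\omega$, and that $W(i,x+x')=W(i,x)W(i,x')$. Let $A$ be generated by these unitaries and $Z(M)$. It is $\Gamma$-invariant, and hence $G$-invariant by continuity. Note that $z_g\alpha_g(a)=z_ga$ for $a\in A$.

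In case (D), take any point realization, and let $q\in A$ be the characteristic function of $\{y\mid gy=y\}$. It is the largest projection in $A$ with $q\alpha_g(a)=qa$ for all $a\in A$. In particular $z_g\leq q$. For the converse, let $x\in S$, $x^\circ=x-\tau(x)$ and $d=\alpha_g(x^\circ)-x^\circ$. Then $qW(1,d)=q$, so $q\leq|J^{-1}\sum_{j=1}^JW(1,jd)|^2$. It follows that
\[
\tau(q)\leq\frac1{J^2}\sum_{i,j=1}^J\exp\bigl(-(i-j)^2\tau(d^2)/2\bigr)\longrightarrow1-\mathrm{supp}\,\tau(d^2).
\]
Hence $\bar q=\mathrm{supp}\,\tau(q)$ annihilates $d$. It also annihilates $\alpha_g(\tau(x))-\tau(x)\in Z(M)$, because $q$ does. Therefore $\bar q(\alpha_g(x)-x)=0$, and (\ref{eq:S}) gives $q\leq\bar q\leq z_g$.

In case (F), let $A_i$ be generated by $W(i,x)$, $x\in V$. By (i) and (ii), the $A_i$ are independent with respect to $\tau$, and $W(1,x)\mapsto W(i,x)$ defines a trace preserving equivariant isomorphism. By (iii) and (\ref{eq:S}), the kernel of the action on $A_1$ is $N$. Take a separable unital invariant weakly dense $C^*$-subalgebra of $A_1$ on which the action is pointwise norm continuous. Its spectrum $Y_1$ is a compact metrizable space with a faithful continuous action of $G/N$, and $\tau$ gives an invariant measure of full support. Let $Y_0\subset Y_1^{\mathbf N}$ be the set of sequences which are dense in $Y_1$. It is an invariant conull Borel set, and $G/N$ acts freely on it. A bijection $\mathbf N\cong\mathbf N^2$ gives $A\cong L^\infty(Y_1^{\mathbf N})\cong L^\infty(Y_0^{\mathbf N})$. \hfill$\Box$

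\medskip
Set $P=M\vee A\subset M^\omega$. It has separable predual, and $A\subset Z(P)$. We associate an element $[F]\in P$ with a bounded Borel map $F:Y\to M$ as follows. In case (F) we have $\varphi(xa)=\varphi(x)\tau(a)$ for $x\in M$ and $a\in A$. Thus $P=M\bar\otimes L^\infty(Y)$, and $[F]$ has its usual meaning. In case (D) we consider only maps which take constant values $F_i$ on the pieces of a countable Borel partition of $Y$. We put $[F]=\sum_iF_ie_i$, where $e_i\in A$ are the corresponding projections. In both cases $F\mapsto[F]$ is a $*$-homomorphism, and
\[
\alpha_g([F])=[\,y\mapsto\alpha_g(F(g^{-1}y))\,].
\]
For a Borel map $f:Y\to G$, define
\[
n(g,y)=gf(g^{-1}y)f(y)^{-1},\qquad p_g=[\,y\mapsto z_{n(g,y)}\,].
\]
Then $p_g$ is a projection in $A$. By Lemma \ref{lem:gauss}, it is the characteristic function of the set of $y$ fixed by $n(g,y)$. Our Rohlin type theorem provides maps $f$ which are almost equivariant modulo the stabilizers.

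\begin{thm}\label{thm:rohlin}
For any compact $K\subset G$ and $\varepsilon>0$, there is a Borel map $f:Y\to G$ such that $\varphi(1-p_g)<\varepsilon$ for all $g\in K$.
\end{thm}
\textbf{Proof.} Consider case (D). By \cite{OW}, \cite{CFW}, the orbit equivalence relation of a nonsingular action of $G$ is, off a null set, an increasing union of finite Borel equivalence relations $\mathcal R_j$. Let $r_j$ be a Borel selector for $\mathcal R_j$, and choose a Borel map $f$ with $y=f(y)r_j(y)$. If $(g^{-1}y,y)\in\mathcal R_j$, then $n(g,y)$ fixes $y$. So it suffices to take $j$ large.

In case (F), put $Q=G/N$. Since $G\to Q$ has a Borel section, we may regard $K$ as a subset of $Q$ and construct a map into $Q$. Denote left Haar measure by $|\cdot|$. By F\o lner's condition there is a compact set $E\subset Q$ with $|E\cap gE|>(1-\varepsilon)|E\cup gE|$ for $g\in K$. Let $L$ be a compact neighborhood of $e$ containing $E\cup KE$. By the existence of lacunary sections (\cite{Fo}, \cite{Ke}), there is a Borel set $C\subset Y_0$ meeting every orbit such that $qC\cap C=\emptyset$ for $q\in L^{-1}L\setminus\{e\}$.

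Set $\Pi(y)=\{q\in Q\mid q^{-1}y\in C\}$ for $y\in Y_0$. Then $\Pi(gy)=g\Pi(y)\neq\emptyset$, and $\Pi(y)$ has at most one point in $L$. Hence $B\mapsto\int\#(\Pi(y)\cap B)\,d\mu_0(y)$ is a nonzero, locally finite, left invariant measure on $Q$. So there is $\kappa>0$ such that $\Pi(y)$ meets a Borel set $B\subset L$ with probability $\kappa|B|$.

Let $B\subset L$ with $|B|>0$, and $y=(y_i)\in Y_0^{\mathbf N}$. Almost surely there is a least $i$ such that $\Pi(y_i)$ meets $B$. Let $f_B(y)$ be the point of intersection. (This is the sampling rule of min-wise hashing \cite{Br}.) By independence, $f_B$ is uniformly distributed on $B$. For $g\in K$ we have $gf_E(g^{-1}y)=f_{gE}(y)$. Moreover $f_{gE}(y)=f_E(y)$ whenever $f_{E\cup gE}(y)\in E\cap gE$, and this has probability greater than $1-\varepsilon$. So $f=f_E$ works. \hfill$\Box$

\medskip
We need some rules for computing in $P$. For $x=(x_k)\in P$ and $\xi\in\cH$, let $x\xi=(x_k\xi)$ and $\xi x=(\xi x_k)$ in the Hilbert space ultrapower of $\cH$. Their squared norms are values of normal functionals at $x^*x$ and $xx^*$. So both vectors depend strong* continuously on $x$ in bounded sets. In particular $a\xi=\xi a$ for $a\in A$. For a projection $p\in A$ and $\|x\|\leq2$, we get
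\begin{equation}\label{eq:cut}
\|x\xi-\eta x\|\leq\|(px)\xi-\eta(px)\|+2\|(1-p)\xi\|+2\|(1-p)\eta\|.
\end{equation}

\begin{lem}\label{lem:P}
$(1)$ Let $F_k:Y\to M$ be uniformly bounded Borel maps. In case {\rm(D)} assume that they are constant on the pieces of one countable Borel partition. If $\|F_k(y)\xi-\eta F_k(y)\|\to0$ for a.e.\ $y$, then $\|[F_k]\xi-\eta[F_k]\|\to0$.\\
$(2)$ The set $\cD$ of unitaries of $P$ represented by unitaries of $\cB$ is dense in $U(P)$.
\end{lem}
\textbf{Proof.} (1) If $F$ takes values $F_i$ on a countable partition $\{e_i\}$, then $[F]\xi-\eta[F]=\sum_ie_i(F_i\xi-\eta F_i)$. Its squared norm is
\[
\sum_i\|\tau(e_i)^{1/2}(F_i\xi-\eta F_i)\|^2 .
\]
The $\tau(e_i)$ are central and have sum $1$, so dominated convergence settles case (D). In case (F) the sum equals $\int\|F(y)\xi-\eta F(y)\|^2d\mu(y)$. This formula extends to all bounded Borel $F$ by approximation, and dominated convergence applies again.

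(2) The elements of $P$ represented in $\cB$ form a weakly dense $*$-subalgebra. By Kaplansky's density theorem, the exponentials of its skew-adjoint elements are dense in $U(P)$. \hfill$\Box$

\section{Classification}

The following is our main theorem.

\begin{thm}\label{thm:main}
Let $M$ be a von Neumann algebra with separable predual, and $\alpha,\beta$ actions of $G$ on $M$. Assume one of the following.\\
{\rm(D)} $G$ is a countable discrete amenable group.\\
{\rm(F)} $G$ is second countable and locally compact, $M$ is a factor, $\alpha$ and $\beta$ are regular, and $G/N(\alpha)$ is amenable.\\
Then $\Ad v_g\circ\alpha_g=\theta\beta_g\theta^{-1}$ for some $\alpha$-cocycle $v$ and $\theta\in\cInt(M)$ if and only if the following conditions hold.\\
{\rm(a)} $\theta_g:=\beta_g\alpha_g^{-1}\in\cInt(M)$ for all $g\in G$.\\
{\rm(b)} $z(\alpha_g)=z(\beta_g)=:z_g$ for all $g\in G$.\\
{\rm(c)} There is a Borel family $b_n\in U(Mz_n)$, $n\in G$, such that for all $g,m,n\in G$,
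\begin{align}
&\beta_n=\Ad b_n\circ\alpha_n\ \mbox{ on }Mz_n,\tag{c1}\\
&b_m\alpha_m(b_n)=z_mz_nb_{mn},\tag{c2}\\
&\beta_g(b_{g^{-1}ng})\,c(\theta_g,\alpha_n)=b_n.\tag{c3}
\end{align}
If {\rm(a)} and {\rm(b)} hold and $z_g=0$ for $g\neq e$, then {\rm(c)} is automatic. In this case, given $\varepsilon>0$ and a compact $K\subset G$, we can choose $v$ with $\|v_g-1\|_\varphi<\varepsilon$ for $g\in K$.
\end{thm}

Here $b_n=0$ if $z_n=0$. The main theorem of \cite{M-EK} is the case of (D) where $M$ is a McDuff factor and $z_g=0$ for $g\ne e$.

When (a) and (b) hold, we call a family $b$ as in (c) a \emph{matching} from $\alpha$ to $\beta$. The next lemma shows that our conditions are necessary.

\begin{lem}\label{lem:match}
$(1)$ Let $b$ be a matching from $\alpha$ to $\beta$, and $b'$ a matching from $\beta$ to $\gamma$. Then $b'b$ is a matching from $\alpha$ to $\gamma$, and $b^*$ is a matching from $\beta$ to $\alpha$.\\
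$(2)$ For an $\alpha$-cocycle $v$, the family $z_nv_n$ is a matching from $\alpha$ to $\Ad v\circ\alpha$. For $\theta\in\cInt(M)$, the family $c(\theta,\alpha_n)$ is a matching from $\alpha$ to $\theta\alpha\theta^{-1}$.
\end{lem}
\textbf{Proof.} (1) Conditions (c1) and (c2) follow from $b_m\alpha_m(x)=\beta_m(x)b_m$. Put $n'=g^{-1}ng$ and $\theta'_g=\gamma_g\beta_g^{-1}$. By Lemma \ref{lem:c},
\begin{align*}
\gamma_g(b'_{n'}b_{n'})c(\theta_g'\theta_g,\alpha_n)
&=\gamma_g(b'_{n'})\,\theta_g'\bigl(\beta_g(b_{n'})c(\theta_g,\alpha_n)\bigr)\,c(\theta_g',\alpha_n)\\
&=\gamma_g(b'_{n'})c(\theta_g',\beta_n)b_n=b_n'b_n,\\
\alpha_g(b_{n'}^*)c(\theta_g^{-1},\beta_n)
&=\alpha_g(b_{n'}^*)\,\theta_g^{-1}\bigl(b_nc(\theta_g,\alpha_n)^*\bigr)\,b_n^*=b_n^*.
\end{align*}
(2) For $b_n=z_nv_n$, (c1) and (c2) are clear. The left hand side of (c3) is $z_nv_g\alpha_g(v_{g^{-1}ng})\alpha_n(v_g^*)=z_nv_n$. Taking $v_g=w\alpha_g(w^*)$ gives the second assertion for $\theta=\Ad w$. The general case follows by continuity. \hfill$\Box$

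\medskip
Now assume (a), (b), (c), and fix a matching $b$. We will perturb $\alpha$ by arbitrary Borel families of unitaries. We then have to record the resulting 2-cocycle, as well as the effect on the centrally trivial part.

Put $H=G$ in case (D) and $H=N$ in case (F). Equip $G$ and $H$ with probability measures equivalent to their Haar measures, and use these in all integrals. For a Polish space $T$, let $L^0(G,T)$ be the Polish space of classes of Borel maps, with convergence in measure. Set
\[
\cU=L^0(G,U(M)),\qquad \cG=\cU\rtimes\cInt(M).
\]
Let $\cX$ be the Polish space of triples
\[
(\gamma,w,a)\in L^0(G,\Aut(M))\times L^0(G\times G,U(M))\times L^0(H\times G,M_1)
\]
with $a(n,g)\in U(Mz_n)$ a.e. For $u\in\cU$ and $\theta\in\cInt(M)$, define
\begin{align*}
u\cdot(\gamma,w,a)&=\bigl(\Ad u_g\circ\gamma_g,\ u_g\gamma_g(u_h)w(g,h)u_{gh}^*,\ u_{ng}a(n,g)\alpha_n(u_g^*)\bigr),\\
\theta\cdot(\gamma,w,a)&=\bigl(\theta\gamma_g\theta^{-1},\ \theta(w(g,h)),\ \theta(a(n,g))c(\theta,\alpha_n)\bigr).
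\end{align*}
By Lemma \ref{lem:c}(1) and (2), this is an action of the Polish group $\cG$. Passing to a.e.\ convergent subsequences shows that it is continuous. We consider the two points
\[
x_\alpha=(\alpha_g,1,z_n),\qquad x_\beta=(\beta_g,1,b_n).
\]
A direct computation gives
\begin{equation}\label{eq:inner}
\Ad w\cdot x_\alpha=(w\alpha_g(w^*))_g\cdot x_\alpha,\qquad w\in U(M).
\end{equation}
Hence $\cU x_\alpha$ is dense in $\cG x_\alpha$. Our aim is to show $x_\beta\in\cG x_\alpha$. We begin with an approximate version.

\begin{prop}\label{prop:approx}
The point $x_\beta$ lies in the closure of $\cU x_\alpha$.
\end{prop}
\textbf{Proof.} For $U\in L^0(G,U(P))$ and $\xi\in\cH$, set
\begin{align*}
\Delta_\xi(U)={}&\int_G\|U_g\alpha_g(\xi)-\beta_g(\xi)U_g\|\,dg
+\int_{G\times G}\|(U_g\alpha_g(U_h)U_{gh}^*-1)\xi\|\,dg\,dh\\
&+\int_{H\times G}\|(U_{mg}z_m\alpha_m(U_g^*)-b_m)\xi\|\,dm\,dg .
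\end{align*}
Given $\varepsilon>0$ and a finite set $\Xi\subset\cH$, we must find $u\in\cU$ with $\Delta_\xi(u)<\varepsilon$ for $\xi\in\Xi$.

It suffices to find such an element $U$ in $L^0(G,U(P))$. Indeed, $\Delta_\xi$ is continuous, so by Lemma \ref{lem:P}(2) we may then assume that $U$ takes finitely many values, all in $\cD$. Represent each value by a unitary of $\cB$, and let $u^k\in\cU$ be obtained by taking $k$-th terms. Divide the domains of integration into finitely many sets on which the relevant values of $U$ are constant. On each set, the second and third integrands are equicontinuous functions of $g$ and of $(m,z_m,b_m)$ respectively, by Lemma \ref{lem:equi}. The first integrand is an equicontinuous function of $(\alpha_g(\xi),\beta_g(\xi))$. Thus $\lim_{k\to\omega}\Delta_\xi(u^k)=\Delta_\xi(U)$ by $(*)$.

Using a countable dense subset of $U(M)$, choose Borel maps $s\mapsto t^k_s\in U(M)$ with $\Ad t^k_s\to\theta_s$ for every $s\in G$. Put $\hat b_n=b_n+1-z_n\in U(M)$. Let $f:Y\to G$ be a Borel map. For $g\in G$ and $y\in Y$, write
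\[
s=f(y),\quad s'=f(g^{-1}y),\quad r=ss'^{-1},\quad n=n(g,y)=gr^{-1},
\]
and define
\[
d^k=t^k_s\alpha_r(t^k_{s'})^*,\qquad U^k_g(y)=\hat b_n\alpha_n(d^k),\qquad U_g^k=[\,y\mapsto U_g^k(y)\,].
\]
Since $\Ad d^k\circ\alpha_r=(\Ad t^k_s\circ\alpha_s)(\Ad t^k_{s'}\circ\alpha_{s'})^{-1}\to\beta_r$, we have $\Ad d^k\to\theta_r$. We examine the three terms of $\Delta_\xi(U^k)$.

First, $\Ad U^k_g(y)\circ\alpha_g\to\Ad\hat b_n\circ\alpha_n\beta_r$. By (c1), it follows that
\[
z_nU_g^k(y)\alpha_g(\xi)-\beta_g(\xi)z_nU^k_g(y)\to0 .
\]
Lemma \ref{lem:P}(1) yields
\begin{equation}\label{eq:first}
\|(p_gU_g^k)\alpha_g(\xi)-\beta_g(\xi)(p_gU^k_g)\|\to0 .
\end{equation}

Next, let $r',n',d'^k$ be the data attached to $(h,g^{-1}y)$, and put $l=rn'r^{-1}$. The data attached to $(gh,y)$ are then $rr'$, $nl$ and $d^k\alpha_r(d'^k)$. Hence
\[
U^k_g(y)\alpha_g(U_h^k(g^{-1}y))U_{gh}^k(y)^*=\hat b_n\,\alpha_n\bigl(d^k\alpha_r(\hat b_{n'})\alpha_l(d^{k})^*\bigr)\,\hat b_{nl}^*.
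\]
Multiply this by $z_n\alpha_g(z_{n'})=z_n\alpha_n(z_l)=z_nz_l$. The result is
\[
b_n\,\alpha_n\bigl(\Ad d^k(\alpha_r(b_{n'}))\,c(\Ad d^k,\alpha_l)\bigr)\,\hat b_{nl}^*.
\]
By Lemma \ref{lem:c}, (c3) and (c2), it converges strongly to
\[
b_n\alpha_n\bigl(\beta_r(b_{r^{-1}lr})c(\theta_r,\alpha_l)\bigr)\hat b_{nl}^*=b_n\alpha_n(b_l)\hat b_{nl}^*=z_nz_l .
\]
So Lemma \ref{lem:P}(1), with $\eta=0$, gives
\begin{equation}\label{eq:second}
\|p_g\alpha_g(p_h)(U_g^k\alpha_g(U_h^k)U_{gh}^{k*}-1)\xi\|\to0 .
\end{equation}

Finally, let $m\in H$ and suppose $my=y$. The data attached to $(mg,y)$ are $r$, $mn$ and $d^k$. By (c2),
\[
z_nz_mU^k_{mg}(y)\alpha_m(U^k_g(m^{-1}y))^*=z_nz_m\hat b_{mn}\alpha_m(\hat b_n)^*=z_nb_m .
\]
In both cases $z_m$ is the characteristic function of $\{y\mid my=y\}$. Therefore
\begin{equation}\label{eq:third}
p_g(U^k_{mg}z_m\alpha_m(U_g^{k*})-b_m)=0 .
\end{equation}

By (\ref{eq:cut}) and (\ref{eq:first})--(\ref{eq:third}), $\limsup_k\Delta_\xi(U^k)$ is at most
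\begin{align*}
&2\int_G\bigl(\|(1-p_g)\alpha_g(\xi)\|+\|(1-p_g)\beta_g(\xi)\|+\|(1-p_g)\xi\|\bigr)\,dg\\
&\quad+2\int_{G\times G}\|(1-p_g\alpha_g(p_h))\xi\|\,dg\,dh .
\end{align*}
Theorem \ref{thm:rohlin} gives a sequence of maps $f$ along which $p_g\to1$ strongly for every $g$. By dominated convergence, the bound is less than $\varepsilon$ for all $\xi\in\Xi$ if $f$ is suitably chosen. We then take $U=U^k$ with $k$ large. \hfill$\Box$

\medskip
The second ingredient is an approximate 1-cohomology vanishing. The third coordinate of $\cX$ takes the place of central freeness here.

\begin{lem}\label{lem:stab}
For every neighborhood $V$ of $1$ in $\cG$, there is an open neighborhood $O$ of $x_\alpha$ such that $O\cap\cU x_\alpha\subset Vx_\alpha$.
\end{lem}
\textbf{Proof.} Otherwise there are $u^k\in\cU$ with $u^k\cdot x_\alpha\to x_\alpha$ and $u^k\cdot x_\alpha\notin Vx_\alpha$ for all $k$. Choose $\varepsilon>0$ and a finite set $\Xi\subset\cH$ such that the product of $\theta\in\cInt(M)$ and $v\in\cU$ lies in $V$ whenever
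\[
\|\theta(\xi)-\xi\|<\varepsilon,\qquad\int_G\|(v_g-1)\xi\|\,dg<\varepsilon,\qquad\xi\in\Xi .
\]

We may assume that the three coordinates of $u^k\cdot x_\alpha$ converge almost everywhere. By Fubini's theorem, there is a conull Borel set $G_0\subset G$ such that each $s\in G_0$ has the following properties.
\begin{itemize}
\item[(i)] The sequence $(u_s^k)_k$ is centralizing.
\item[(ii)] $u_g^k\alpha_g(u_s^k)-u^k_{gs}\to0$ strongly for a.e.\ $g\in G$.
\item[(iii)] $z_n(u^k_{ns}-u_s^k)\to0$ strongly for a.e.\ $n\in H$.
\end{itemize}
In (iii) we used $z_n(\alpha_n(u_s^k)-u^k_s)\to0$, which follows from (i).

We claim that the convergence in (iii) holds for every $n\in G$ such that $s,ns\in G_0$. This is clear in case (D), and when $z_n=0$. In case (F) with $n\in N$, choose $m\in N$ such that both $u^k_{mns}-u^k_{ns}$ and $u^k_{mns}-u^k_s$ tend to $0$. Almost every $m$ has this property, and the claim follows.

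By Theorem \ref{thm:rohlin}, choose $f$ such that $2\int_G\|(1-p_g)\xi\|\,dg<\varepsilon$ for $\xi\in\Xi$. Replacing $f(y)$ by $f(y)t$, with $t\in G$ fixed, does not change $n(g,y)$. So by Fubini's theorem we may assume $f(y)\in G_0$ for a.e.\ $y$. Set
\[
W^k=[\,y\mapsto u^k_{f(y)}\,]\in U(P).
\]
By (i) and Lemma \ref{lem:P}(1), $\|W^k\xi-\xi W^k\|\to0$.

Write $s=f(y)$, $s'=f(g^{-1}y)$ and $n=n(g,y)$, so that $gs'=ns$. The map $(g,y)\mapsto(g,g^{-1}y)$ preserves the measure class of $G\times Y$. Hence, for a.e.\ $(g,y)$, the elements $s$, $s'$ and $gs'$ lie in $G_0$, and the convergence in (ii) holds for $(g,s')$. For such $(g,y)$,
\[
z_n(u^k_g\alpha_g(u^k_{s'})-u_s^k)=z_n(u^k_g\alpha_g(u^k_{s'})-u_{gs'}^k)+z_n(u^k_{ns}-u^k_s)\to0 .
\]
By Lemma \ref{lem:P}(1), $\|p_g(u_g^k\alpha_g(W^k)-W^k)\xi\|\to0$ for a.e.\ $g$. By (\ref{eq:cut}), we can fix $k$ such that $W=W^k$ satisfies
\[
\|W\xi-\xi W\|<\varepsilon,\qquad\int_G\|(W^*u_g^k\alpha_g(W)-1)\xi\|\,dg<\varepsilon,\qquad\xi\in\Xi .
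\]
These inequalities persist if we replace $W$ by a nearby element of $\cD$. Represent it by a unitary of $\cB$, and apply Lemma \ref{lem:equi} and $(*)$ to the distribution of $(g,u^k_g)$ on $G\times M_1$. We find $w\in U(M)$ satisfying the same inequalities. Put $v_g=w^*u_g^k\alpha_g(w)$. Then (\ref{eq:inner}) gives $u^k\cdot x_\alpha=\Ad w\cdot(v\cdot x_\alpha)\in Vx_\alpha$, a contradiction. \hfill$\Box$

\medskip
We use the intertwining argument in the following form. It is well known in the theory of Polish groups; compare \cite[Proposition 3.2]{KR}.

\begin{lem}\label{lem:inter}
Let a Polish group $\cG$ act continuously on a metrizable space. Let $x,x'$ be points with the same orbit closure $\cZ$. Suppose that for every neighborhood $V$ of $1$, the sets $\overline{Vx}$ and $\overline{Vx'}$ are neighborhoods in $\cZ$ of $x$ and $x'$ respectively. Then $\cG x=\cG x'$.
\end{lem}
\textbf{Proof.} For an open set $V\subset\cG$, let $I(V)$ and $I'(V)$ be the interiors in $\cZ$ of $\overline{Vx}$ and $\overline{Vx'}$. By translation, $Vx\subset I(V)$ and $Vx'\subset I'(V)$. Call a pair $(V,V')$ of open sets good if $I(V)\cap I'(V')\ne\emptyset$. The pair $(\cG,\cG)$ is good. If $(V,V')$ is good, there is $g\in V$ with $gx\in I'(V')$. The pair then remains good when $V$ is replaced by any open neighborhood of $g$. We can shrink $V'$ in the same way.

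Alternating these steps, we get good pairs $(V_j,V_j')$ with $\overline{V_{j+1}}\subset V_j$ and $\overline{V'_{j+1}}\subset V'_j$, whose diameters tend to $0$ in a complete metric. They shrink to points $g$ and $g'$. Since $\overline{V_jx}$ meets $\overline{V_j'x'}$ for all $j$, we have $gx=g'x'$. \hfill$\Box$

\medskip
\noindent
\textbf{Proof of Theorem \ref{thm:main}.} Necessity follows from Lemma \ref{lem:match}. Conversely, assume (a), (b), (c). By Proposition \ref{prop:approx}, $x_\beta\in\overline{\cG x_\alpha}$. Since $\cU x_\alpha$ is dense in $\cG x_\alpha$, Lemma \ref{lem:stab} shows that $\overline{Vx_\alpha}$ is a neighborhood of $x_\alpha$ in $\overline{\cG x_\alpha}$ for each neighborhood $V$ of $1$.

Consider the map $(\gamma,w,a)\mapsto(\gamma,w,a(n,g)b_n^*)$. By (c1) and Lemma \ref{lem:c}(4), it is an equivariant homeomorphism from $\cX$ onto the $\cG$-space defined with $\beta$ in place of $\alpha$. It sends $x_\beta$ to $(\beta_g,1,z_n)$ and $x_\alpha$ to $(\alpha_g,1,b_n^*)$. As $b^*$ is a matching from $\beta$ to $\alpha$, the preceding paragraph holds with $x_\alpha$ and $x_\beta$ exchanged. Hence Lemma \ref{lem:inter} applies, and there are $v\in\cU$ and $\theta\in\cInt(M)$ with $v\cdot x_\alpha=\theta\cdot x_\beta$. The first two coordinates read
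\[
\Ad v_g\circ\alpha_g=\theta\beta_g\theta^{-1}\ \mbox{ a.e.},\qquad v_g\alpha_g(v_h)=v_{gh}\ \mbox{ a.e.}
\]
An almost everywhere multiplicative Borel map from $G$ to a Polish group agrees almost everywhere with a continuous homomorphism \cite[Appendix B]{Zi}. We apply this to $g\mapsto(v_g,g)\in U(M)\rtimes_\alpha G$. So we may assume that $v$ is a continuous cocycle. The first identity then holds for all $g$ by continuity.

Suppose finally that $z_g=0$ for $g\ne e$. Then $b_e=1$ defines a matching. Let $v,\theta$ be as above. Take $f$ from Theorem \ref{thm:rohlin} for $K$ and $\varepsilon^2/4$, and put $W=[\,y\mapsto v_{f(y)}\,]$. The cocycle identity gives $p_gW^*v_g\alpha_g(W)=p_g$. Therefore
\[
\max_{g\in K}\|W^*v_g\alpha_g(W)-1\|_\varphi<\varepsilon .
\]
By compactness of $K$ we may replace $W$ by an element of $\cD$. By Lemma \ref{lem:equi} and $(*)$, we may then replace it by some $w\in U(M)$. The cocycle $w^*v_g\alpha_g(w)$ and the automorphism $\Ad w^*\circ\theta$ have the required properties. \hfill$\Box$

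\medskip
We turn to applications. Let $M$ be a factor and $G$ a countable discrete group. We say that $\alpha$ and $\beta$ have \emph{the same pointwise invariants} if
\[
N(\alpha)=N(\beta)=:N,\quad\beta_g\alpha_g^{-1}\in\cInt(M)\ \ (g\in G),\quad\beta_n\alpha_n^{-1}\in\Int(M)\ \ (n\in N).
\]
In this case choose any unitaries $b_n$, $n\in N$, with $\beta_n=\Ad b_n\circ\alpha_n$ and $b_e=1$. By Lemma \ref{lem:c}(2), there are scalars $\lambda(g,n),\mu(m,n)\in\mathbf T$ such that
\[
b_m\alpha_m(b_n)=\mu(m,n)b_{mn},\qquad\beta_g(b_{g^{-1}ng})c(\theta_g,\alpha_n)=\lambda(g,n)b_n .
\]

Recall that Jones' group $\Lambda(G,N)$ classifies the central extensions of $N$ by $\mathbf T$ with an action of $G$ which fixes $\mathbf T$, lifts the conjugation action, and restricts on $N$ to conjugation by lifts \cite{J-act}. The pair $(\lambda,\mu)$ is the cocycle of such an extension, namely of
\[
\{(b,n)\in U(M)\rtimes_\alpha N\mid\beta_n=\Ad b\circ\alpha_n\}.
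\]
Here $g$ acts as the composition of the automorphisms $(b,n)\mapsto(\alpha_g(b),gng^{-1})$ and $(b,n)\mapsto(\theta_g(b)c(\theta_g,\alpha_n),n)$ of $U(M)\rtimes_\alpha N$, applied in this order. The second one is the limit of the conjugations by $(w_k,e)$, for any $w_k$ with $\Ad w_k\to\theta_g$. Lemma \ref{lem:c}(1) and (3) show that this defines an action, and $n\in N$ acts as conjugation by $(b_n,n)$. We call
\[
\chi(\beta,\alpha)=[\lambda,\mu]\in\Lambda(G,N)
\]
the \emph{relative characteristic invariant}. It is trivial exactly when the $b_n$ can be multiplied by scalars to form a matching. So case (F) of Theorem \ref{thm:main} gives the following.

\begin{cor}\label{cor:factor}
Let $\alpha,\beta$ be actions of a countable discrete group $G$ on a factor $M$, with $G/N(\alpha)$ amenable. They are strongly cocycle conjugate if and only if they have the same pointwise invariants and $\chi(\beta,\alpha)=1$.
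\end{cor}

The computation in Lemma \ref{lem:match}(1), with the scalars retained, gives
\[
\chi(\gamma,\alpha)=\chi(\gamma,\beta)\chi(\beta,\alpha).
\]
Suppose that $N$ acts by inner automorphisms, say $\alpha_n=\Ad a_n$ and $\beta_n=\Ad a'_n$. Then $c(\theta,\alpha_n)=\theta(a_n)a_n^*$. Taking $b_n=a_n'a_n^*$, we find $\chi(\beta,\alpha)=\chi(\beta)\chi(\alpha)^{-1}$, the quotient of the usual characteristic invariants. In the setting of \cite{M-EK} we can determine the range in general.

\begin{cor}
Let $\alpha$ be any action of a countable discrete amenable group $G$ on a McDuff factor $M$. Consider the actions $\beta$ with the same pointwise invariants as $\alpha$. Then $\beta\mapsto\chi(\beta,\alpha)$ induces a bijection from their strong cocycle conjugacy classes onto $\Lambda(G,N(\alpha))$.
\end{cor}
\textbf{Proof.} The map is well defined and injective by Corollary \ref{cor:factor} and the product formula. Put $N=N(\alpha)$, and let $R$ be the injective factor of type II$_1$. By \cite[Theorem A]{SW}, $\alpha$ is cocycle conjugate to $\alpha\otimes\id_R$. So $N(\alpha\otimes\id_R)=N$, and it suffices to prove surjectivity for $\alpha\otimes\id_R$.

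Let $\chi\in\Lambda(G,N)$. There is an action $\sigma$ of $G$ on $R$ with $\sigma^{-1}(\Int(R))=N$ and characteristic invariant $\chi$ (\cite[Proposition 1.5.8]{J-act}, \cite[Section 7]{M-unif}). Put $\beta=\alpha\otimes\sigma$. For $n\in N$, $\beta_n$ is an inner perturbation of $\alpha_n\otimes\id_R$, and so is centrally trivial. For $g\notin N$, $\beta_g$ moves some centralizing sequence $(x_k\otimes1)$. Moreover $\id\otimes\sigma_g$ is a limit of automorphisms $\Ad(1\otimes w_k)$. Thus $\beta$ and $\alpha\otimes\id_R$ have the same pointwise invariants, and $c(\id\otimes\sigma_g,\alpha_n\otimes\id_R)=1$. Taking $b_n=1\otimes a_n$ with $\sigma_n=\Ad a_n$, we get $\chi(\beta,\alpha\otimes\id_R)=\chi$. \hfill$\Box$

\medskip
For $G=\mathbf Z$ we obtain an outer conjugacy theorem for every factor and every asymptotic period. The case of McDuff factors and period $0$ is due to Connes \cite{Co-auto}. The asymptotic period $p_a(\alpha)\geq0$ of an automorphism is defined by $N(\alpha)=p_a(\alpha)\mathbf Z$.

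\begin{cor}
Let $\alpha,\beta$ be automorphisms of a factor $M$, and $p=p_a(\alpha)$. Then $\Ad v\circ\alpha=\theta\beta\theta^{-1}$ for some $v\in U(M)$ and $\theta\in\cInt(M)$ if and only if $\beta\alpha^{-1}\in\cInt(M)$, $p_a(\beta)=p$, and there is $b\in U(M)$ with
\[
\beta^p=\Ad b\circ\alpha^p,\qquad\beta(b)\,c(\beta\alpha^{-1},\alpha^p)=b .
\]
\end{cor}
\textbf{Proof.} We apply Corollary \ref{cor:factor}. The case $p=0$ is clear. For $p>0$, extend a unitary $b$ with $\beta^p=\Ad b\circ\alpha^p$ to a cocycle on $p\mathbf Z$. Then $\mu=1$, and $\lambda$ is a bicharacter. Since $\mathbf Z$ is abelian, $\lambda$ does not depend on the choice of the $b_n$. Hence $\chi(\beta,\alpha)=1$ if and only if $\lambda(1,p)=1$. \hfill$\Box$

\medskip
For locally compact groups, the case $N=\{e\}$ of Theorem \ref{thm:main} reads as follows. It was proved in \cite{MT} for $\mathbf R$, and in \cite{Ni} for groups with a compact open subgroup.

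\begin{cor}
Let $G$ be a second countable amenable locally compact group, and $\alpha,\beta$ centrally free actions of $G$ on a factor $M$. They are strongly cocycle conjugate if and only if $\beta_g\alpha_g^{-1}\in\cInt(M)$ for all $g\in G$. The cocycle can be chosen arbitrarily close to $1$ on any given compact set.
\end{cor}

\noindent
\textbf{Remark.} Regularity cannot be omitted in case (F), even for $G=\mathbf T$ and $M=R$. Let $T$ be a weakly mixing measure preserving transformation of a nonatomic standard probability space $X$. Let $\alpha^T$ be the dual action on $L^\infty(X)\rtimes_T\mathbf Z\cong R$. A unitary implementing $\alpha^T_t$ commutes with the maximal abelian subalgebra $L^\infty(X)$. It is therefore an eigenfunction of $T$, which forces $t=1$. All automorphisms of $R$ are approximately inner, and the centrally trivial ones are inner \cite{Co-auto}. So any two of the actions $\alpha^T$ satisfy (a), (b), (c). On the other hand, Takesaki duality recovers $T$ as the dual action on the center of $R\rtimes_{\alpha^T}\mathbf T$. Hence nonisomorphic transformations give actions which are not cocycle conjugate.

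\begin{thebibliography}{99}
\bibitem{Br} A. Z. Broder, \emph{On the resemblance and containment of documents}, Compression and Complexity of Sequences 1997, IEEE, 21--29.
\bibitem{Co-auto} A. Connes, \emph{Outer conjugacy classes of automorphisms of factors}, Ann. Sci. \'Ecole Norm. Sup. \textbf{8} (1975), 383--419.
\bibitem{Co-peri} A. Connes, \emph{Periodic automorphisms of the hyperfinite factor of type II$_1$}, Acta Sci. Math. \textbf{39} (1977), 39--66.
\bibitem{CFW} A. Connes, J. Feldman and B. Weiss, \emph{An amenable equivalence relation is generated by a single transformation}, Ergodic Theory Dynam. Systems \textbf{1} (1981), 431--450.
\bibitem{EvKi} D. E. Evans and A. Kishimoto, \emph{Trace scaling automorphisms of certain stable AF algebras}, Hokkaido Math. J. \textbf{26} (1997), 211--224.
\bibitem{Fo} P. Forrest, \emph{On the virtual groups defined by ergodic actions of $\mathbf R^n$ and $\mathbf Z^n$}, Adv. Math. \textbf{14} (1974), 271--308.
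\bibitem{Ga} E. Gardella, \emph{Equivariant $\mathcal Z$-stability for amenable actions}, arXiv:2611.00995.
\bibitem{GvW} N. Giri and W. von Waldenfels, \emph{An algebraic version of the central limit theorem}, Z. Wahrsch. Verw. Gebiete \textbf{42} (1978), 129--134.
\bibitem{HM} C. Houdayer and A. Marrakchi, \emph{The classification of flows on II$_1$ factors and Connes' bicentralizer problem}, arXiv:2609.11462.
\bibitem{J-act} V. F. R. Jones, \emph{Actions of finite groups on the hyperfinite type II$_1$ factor}, Mem. Amer. Math. Soc. \textbf{28} (1980), no.~237.
\bibitem{JT} V. F. R. Jones and M. Takesaki, \emph{Actions of compact abelian groups on semifinite injective factors}, Acta Math. \textbf{153} (1984), 213--258.
\bibitem{KtST} Y. Katayama, C. E. Sutherland and M. Takesaki, \emph{The characteristic square of a factor and the cocycle conjugacy of discrete group actions on factors}, Invent. Math. \textbf{132} (1998), 331--380.
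\bibitem{Kw} Y. Kawahigashi, \emph{Classification of approximately inner automorphisms of subfactors}, Math. Ann. \textbf{308} (1997), 425--438.
\bibitem{KwST} Y. Kawahigashi, C. E. Sutherland and M. Takesaki, \emph{The structure of the automorphism group of an injective factor and the cocycle conjugacy of discrete abelian group actions}, Acta Math. \textbf{169} (1992), 105--130.
\bibitem{Ke} A. S. Kechris, \emph{Countable sections for locally compact group actions}, Ergodic Theory Dynam. Systems \textbf{12} (1992), 283--295.
\bibitem{KR} A. S. Kechris and C. Rosendal, \emph{Turbulence, amalgamation, and generic automorphisms of homogeneous structures}, Proc. London Math. Soc. \textbf{94} (2007), 302--350.
\bibitem{M-EK} T. Masuda, \emph{Evans-Kishimoto type argument for actions of discrete amenable groups on McDuff factors}, Math. Scand. \textbf{101} (2007), 48--64; arXiv:math/0505311.
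\bibitem{M-unif} T. Masuda, \emph{Unified approach to the classification of actions of discrete amenable groups on injective factors}, J. Reine Angew. Math. \textbf{683} (2013), 1--47; arXiv:1006.1176.
\bibitem{MT} T. Masuda and R. Tomatsu, \emph{Rohlin flows on von Neumann algebras}, Mem. Amer. Math. Soc. \textbf{244} (2016), no.~1153.
\bibitem{Ni} T. Nishihara, \emph{Group actions on von Neumann algebras with compact open subgroups}, arXiv:2608.27827.
\bibitem{Ocn-act} A. Ocneanu, \emph{Actions of discrete amenable groups on von Neumann algebras}, Lecture Notes in Math. \textbf{1138}, Springer, 1985.
\bibitem{OW} D. S. Ornstein and B. Weiss, \emph{Ergodic theory of amenable group actions. I: The Rohlin lemma}, Bull. Amer. Math. Soc. \textbf{2} (1980), 161--164.
\bibitem{Shi} K. Shimada, \emph{Locally compact separable abelian group actions on factors with the Rokhlin property}, Publ. Res. Inst. Math. Sci. \textbf{50} (2014), 363--381.
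\bibitem{ST} C. E. Sutherland and M. Takesaki, \emph{Actions of discrete amenable groups on injective factors of type III$_\lambda$, $\lambda\ne1$}, Pacific J. Math. \textbf{137} (1989), 405--444.
\bibitem{SW} G. Szab\'o and L. Wouters, \emph{Dynamical McDuff-type properties for group actions on von Neumann algebras}, J. Inst. Math. Jussieu \textbf{23} (2024); arXiv:2301.11748.
\bibitem{To} R. Tomatsu, \emph{Centrally free actions of amenable C$^*$-tensor categories on von Neumann algebras}, Comm. Math. Phys. \textbf{383} (2021), 71--152.
\bibitem{Zi} R. J. Zimmer, \emph{Ergodic theory and semisimple groups}, Birkh\"auser, 1984.
\end{thebibliography}
\end{document}
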